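# The hyperfinite II₁ factor is not MF

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hyperfinite II₁ factor $\mathcal R$ is not MF. In fact, it has a finitely generated C\*-subalgebra that embeds in no norm ultraproduct of exact C\*-algebras. Hence a von Neumann algebra is MF if and only if it is finite of type I. The method also gives an operator-norm analogue of MIP\* = RE: approximate solvability of finite systems of \*-polynomial equations is undecidable, with a universal gap. Consequently the universal theories of $\mathcal O_2$ and $B(\ell^2)$ are not computable, and no locally universal C\*-algebra has a computable presentation.

## 1. Introduction

A separable C\*-algebra is *MF* if it embeds in $\prod_n M_{k_n}/\bigoplus_n M_{k_n}$ for some sequence $(k_n)$ [BK]. It is *quasidiagonal* if some such embedding has a completely positive contractive lift. A nonseparable algebra has either property if all its separable subalgebras do.

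The factor $\mathcal R$ is approximated by matrix algebras in the trace norm. We ask whether it has matrix models of any kind in the operator norm. Since every II₁ factor contains $\mathcal R$, this is the same as asking whether any II₁ factor is MF.

### Previous results

Faithful traces on separable nuclear UCT algebras are quasidiagonal, by Tikuisis, White and Winter [TWW]. Gabe [Ga] extended this to faithful amenable traces on separable exact UCT algebras. Thus every separable exact UCT subalgebra of $\mathcal R$ is MF.

Ozawa [Oz] recently proved that $\mathcal R$ is not quasidiagonal, answering a problem in [Br, §6.6] and [STW, Problem X]. Moradi [Mo] used a related construction to show, under a representation-growth hypothesis, that quasidiagonal traces need not form a face. Both proofs use ladders of representations of a Kazhdan group, and both need complete positivity. Moradi uses Stinespring dilations. Ozawa finds an MF algebra $A$ with $A\otimes\mathcal R$ infinite. That does not prevent $\mathcal R$ from being MF, since he also shows that the tensor product of two MF algebras can be infinite.

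Non-MF II₁ factors arise from MIP\* = RE [JNVWY] and from the non-MF groups found in 2026 (see [Ec] and the appendix of [BT]). Those factors are nonamenable. To my knowledge, the question remained open for $\mathcal R$.

Kirchberg's embedding problem asks whether every separable C\*-algebra embeds in an ultrapower of the Cuntz algebra $\mathcal O_2$ [GS]. This is a much weaker requirement than being MF. I recall a negative answer announced by OpenAI [OA], using the full C\*-algebra of $\mathbb Z[1/2]^3\rtimes(\mathrm{SL}_3(\mathbb Z)\times\mathbb Z)$. I have not been able to consult that manuscript and use no result from it. I credit to it the idea of using the doubling map on $\mathbb Z^3\rtimes\mathrm{SL}_3(\mathbb Z)$ against nuclearity, and I do not claim the negative answer itself as new.

### New results

Ultraproducts of C\*-algebras are norm ultraproducts. Embeddings need not be unital.

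**Theorem A.** *There is a finitely generated unital C\*-subalgebra $B\subset\mathcal R$ that embeds in no ultraproduct of exact C\*-algebras, and in no algebra $\prod A_n/\bigoplus A_n$ with all $A_n$ exact. In particular, $\mathcal R$ is not MF.*

The trace of $B$ is faithful and its GNS closure is hyperfinite. By Theorem A, it has no matrix models that are approximately \*-homomorphic in norm, whether or not they are completely positive.

**Corollary B.** *For a von Neumann algebra $\mathcal M$, the following are equivalent.*

1. *$\mathcal M$ is finite of type I.*
2. *$\mathcal M$ is quasidiagonal.*
3. *$\mathcal M$ is MF.*
4. *Every separable C\*-subalgebra of $\mathcal M$ embeds in an ultrapower of $\mathcal O_2$.*

The equivalence of (1) and (2) already follows from [Oz].

The obstruction in Theorem A can be made to simulate any computation. A *system* is a finite set of noncommutative \*-polynomials with rational coefficients and no constant terms. We write them as equations, and read matrix equations entrywise. A *$\delta$-solution* in a C\*-algebra $A$ assigns contractions in $A$ to the variables so that every polynomial has norm at most $\delta$. A *pointed* system has a distinguished variable $p$, and its $\delta$-solutions must also satisfy $\|p\|\ge1-\delta$. A *solution* is a $0$-solution.

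**Theorem C.** *There are a rational $\delta>0$ and an algorithm assigning to each Turing machine $M$, started on the blank tape, a pointed system $\Sigma_M$ such that:*

1. *If $M$ accepts, then $\Sigma_M$ has a solution in a matrix algebra.*
2. *If $M$ rejects, then $\Sigma_M$ has no $\delta$-solution in any C\*-algebra.*
3. *If $M$ never halts, then $\Sigma_M$ has a solution in $\mathcal R$, but no $\delta$-solution in any exact C\*-algebra.*

**Corollary D.**

1. *If a C\*-algebra contains a copy of $M_n$ for every $n$, its universal theory is not computable. This applies to $\mathcal O_2$, $\mathcal O_\infty$, $B(\ell^2)$ and the Calkin algebra.*
2. *No locally universal C\*-algebra has a computable presentation.*

Here $C$ is *locally universal* if every separable C\*-algebra embeds in an ultrapower of $C$. Part (2) refutes the hypothesis studied by Fox, Goldbring and Hart [FGH], which is a priori weaker than a positive answer to Kirchberg's problem. Goldbring and Hart [GH] deduced the tracial analogue of part (1) for $\mathcal R$ from MIP\* = RE. We do not use MIP\* = RE.

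### The idea

We use irreducible representations $\rho_0,\rho_1,\dots$ of a Kazhdan group, of dimensions $7\cdot8^k$. A fixed finite set of equations forces $\rho_{k+1}$ to occur whenever $\rho_k$ does. For approximate solutions, the spectral gap removes the error at each step, so one tolerance works for all $k$. An exact algebra cannot accommodate all the $\rho_k$.

The equations involve nine intertwiners, which allows the multiplicities to decay like $9^{-k}$. Since $8<9$, the whole ladder fits inside $\mathcal R$. This weighting is taken from [Oz]. The difference is that algebraic relations now enforce each step, so complete positivity is not needed.

The algebra $B$ is not exact. Our results do not decide the quasidiagonality problem for nuclear C\*-algebras.

## 2. A ladder of representations

### The representations

Let $\Gamma=\mathbb Z^3\rtimes\mathrm{SL}_3(\mathbb Z)$. This group is finitely presented and has property (T) [BHV, Example 1.7.4]. The map
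$$\alpha(a,g)=(2a,g)$$
is an injective endomorphism of $\Gamma$. The eight translations in $T=\{0,1\}^3$ represent the left cosets of $\alpha(\Gamma)$.

For $k\ge0$, let $Y_k\subset(\mathbb R/\mathbb Z)^3$ be the set of points of order exactly $2^{k+1}$. Then $|Y_k|=7\cdot8^k$. The set $Y_{k+1}$ is the full preimage of $Y_k$ under the eight-to-one map $y\mapsto2y$.

Define a unitary representation $\rho_k$ on $\ell^2(Y_k)$ and an isometry $J_k:\ell^2(Y_k)\to\ell^2(Y_{k+1})$ by
$$(\rho_k(a,g)f)(y)=e^{2\pi i\langle a,y\rangle}f(g^{\mathsf T}y),\qquad (J_kf)(y)=8^{-1/2}f(2y).$$
The matrices of $\rho_0$ have entries in $\{0,\pm1\}$. In particular, $\rho_0\otimes\rho_0$ fixes $\sum_y\delta_y\otimes\delta_y$.

**Lemma 1.** *Each $\rho_k$ is irreducible, and*
$$J_k\rho_k(\gamma)=\rho_{k+1}(\alpha(\gamma))J_k\qquad(\gamma\in\Gamma).$$
*The eight projections $\rho_{k+1}(a)J_kJ_k^*\rho_{k+1}(a)^*$, for $a\in T$, are mutually orthogonal and sum to $1$.*

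*Proof.* The subgroup $\mathbb Z^3$ acts on the basis vectors by distinct characters, so the commutant of $\rho_k$ consists of diagonal operators. A vector modulo $2^{k+1}$ with an odd coordinate can be carried to $(1,0,0)$ by elementary row operations. Hence $\mathrm{SL}_3(\mathbb Z)$ is transitive on $Y_k$, and the commutant consists of scalars.

The intertwining identity follows by substitution. For $a\in\mathbb Z^3\setminus2\mathbb Z^3$,
$$\langle\rho_{k+1}(a)J_kf,J_kf'\rangle=\frac18\sum_{z\in Y_k}f(z)\overline{f'(z)}\sum_{2y=z}e^{2\pi i\langle a,y\rangle}=0,$$
because the character in the inner sum is nontrivial on the 2-torsion subgroup. This proves orthogonality. The projections sum to $1$ by counting dimensions. ∎

From now on $G=\Gamma^r$. We take $r=1$ for Theorem A and $r=3$ for Theorem C. For $c\in\mathbb N_0^r$, put
$$Y_c=Y_{c_1}\times\dots\times Y_{c_r},\qquad \rho_c=\rho_{c_1}\boxtimes\dots\boxtimes\rho_{c_r}.$$
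This outer tensor product is an irreducible representation of $G$ on $\ell^2(Y_c)$.

Let $\iota_j:\Gamma\to G$ be the $j$-th inclusion. Let $\alpha_j:G\to G$ apply $\alpha$ in coordinate $j$, and let $c+1_j$ denote $c$ with coordinate $j$ increased by one. Lemma 1 holds for $\alpha_j$, $\rho_c$ and $\rho_{c+1_j}$, with the isometry and the set $T$ placed in the $j$-th factor.

### Approximate representations

Fix a finite symmetric generating set $S_0$ of $\Gamma$ containing the identity, and put $S=S_0^r$. For a representation $\pi$ of $G$, write
$$h_\pi=\frac1{|S|}\sum_{s\in S}\pi(s).$$
Since $G$ has property (T) and $S$ contains the identity $e$, there is a rational $\theta\in(0,1)$ such that, for every unitary representation $\pi$,
$$\|h_\pi\xi\|\le\theta\|\xi\|\quad\text{whenever $\xi$ is orthogonal to the fixed vectors.}\tag{1}$$
Choose $\theta$ so that this also holds for $(\Gamma,S_0)$. Fix $\lambda$ with $\sqrt\theta<\lambda<1$.

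Fix a finite presentation of $G$ on $S$. Let $\mathrm{Rep}(u)$ be the following system in variables $u(s)$, $s\in S$:
$$u(s)^*=u(s^{-1}),\qquad u(e)u(s)=u(s),\qquad u(s)u(s^{-1})=u(e),$$
together with $u(s_1)\cdots u(s_l)=u(e)$ for each relator $s_1\cdots s_l$. For $g\in G\setminus S$, the symbol $u(g)$ abbreviates the product along a fixed word for $g$.

A solution of $\mathrm{Rep}$ on a Hilbert space is a unitary representation on the range of the projection $u(e)$, extended by zero. For such a solution $\pi$, (1) gives
$$\|h_\pi\|>\theta\iff\pi\text{ has a nonzero fixed vector}\iff\|h_\pi\|=1.\tag{2}$$

**Definition.** Let $u=(u(s))_{s\in S}$ be any tuple of contractions in a C\*-algebra. For a finite-dimensional unitary representation $\sigma$ of $G$, put
$$N(\sigma,u)=\Big\|\frac1{|S|}\sum_{s\in S}\sigma(s)\otimes u(s)\Big\|.$$
We say that $\sigma$ *occurs in* $u$ if $N(\sigma,u)>\lambda$.

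The next lemma is a form of the familiar conflict between exactness and quantum expanders; compare [Wa, Pi]. It uses Kirchberg's characterization of exactness [BO, Theorem 3.9.1]: an exact algebra has a faithful representation that is a point-norm limit of compositions $A\to M_n\to B(H)$ of completely positive contractions.

**Lemma 2.** *Let $u$ be a tuple of contractions in an exact C\*-algebra $A$. The finite-dimensional irreducible representations that occur in $u$ have bounded dimension.*

*Proof.* Let $\sigma$ be irreducible of dimension $d$. We first show that every tuple $b$ of contractions in $M_n$ satisfies
$$N(\sigma,b)^2\le\theta+n/d.\tag{3}$$

Identify $\mathbb C^d\otimes\mathbb C^n$ with the $d\times n$ matrices under the Hilbert–Schmidt norm $\|\cdot\|_2$. Then $\sigma(s)\otimes b(s)$ acts by $X\mapsto\sigma(s)Xb(s)^{\mathsf T}$. Take unit vectors with polar decompositions $X=PV$ and $X'=QW$. Here $P,Q\in M_d$ are positive, have rank at most $n$, and satisfy $\|P\|_2=\|Q\|_2=1$.

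For the contraction $C=Vb(s)^{\mathsf T}W^*$ we have $\|P^{1/2}CQ^{1/2}\|_2^2=\operatorname{Tr}(PCQC^*)\le1$. By Cauchy–Schwarz,
$$\begin{aligned}|\langle\sigma(s)Xb(s)^{\mathsf T},X'\rangle|^2&=\big|\operatorname{Tr}\big(Q^{1/2}\sigma(s)P^{1/2}\cdot P^{1/2}CQ^{1/2}\big)\big|^2\\&\le\operatorname{Tr}(Q\sigma(s)P\sigma(s)^*).\end{aligned}$$
The fixed vectors of $\operatorname{Ad}\sigma$ are the scalar matrices. By (1), the average of the right side over $S$ is at most
$$\theta+\operatorname{Tr}(P)\operatorname{Tr}(Q)/d\le\theta+n/d.$$
Convexity of $|\cdot|^2$ now gives (3).

Choose $\varepsilon>0$ with $\sqrt\theta+\varepsilon<\lambda$. By exactness, there are completely positive contractions $\varphi:A\to M_n$ and $\psi:M_n\to B(H)$ with $\|\psi\varphi(u(s))-u(s)\|\le\varepsilon$ for $s\in S$. Applying (3) to $b(s)=\varphi(u(s))$ gives
$$N(\sigma,u)\le(\theta+n/d)^{1/2}+\varepsilon.$$
This is less than $\lambda$ for large $d$. ∎

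## 3. Moving along the ladder without accumulating error

Write $u\prec v$ for the system consisting of $\mathrm{Rep}(u)$, $\mathrm{Rep}(v)$ and the following equations in nine further variables:
$$\sum_{i=1}^9x_i^*x_i=u(e),\qquad x_iu(s)=v(s)x_i\quad(s\in S,\ 1\le i\le9).\tag{4}$$
The system $u\prec v\circ\alpha_j$ is obtained by replacing $v(s)$ in (4) with $v(\alpha_j(s))$. The system $u\circ\alpha_j\prec v$ is defined in the same way. We allow $u=v$.

The essential point of the next lemma is that the tolerance does not depend on $c$.

**Lemma 3.** *There is $\delta_1>0$ such that the following hold in every C\*-algebra, for all $j$ and all $c\in\mathbb N_0^r$.*

*(a) In a $\delta_1$-solution of $u\prec v\circ\alpha_j$, if $\rho_c$ occurs in $u$, then $\rho_{c+1_j}$ occurs in $v$.*

*(b) In a $\delta_1$-solution of $u\circ\alpha_j\prec v$, if $\rho_{c+1_j}$ occurs in $u$, then $\rho_c$ occurs in $v$.*

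*(c) In a $\delta_1$-solution of $u\prec v$, if $\rho_c$ occurs in $u$, then it occurs in $v$.*

*Proof.* It suffices to treat each part and each $j$ separately. Suppose one of these assertions fails for every tolerance. Then there are $1/n$-solutions $(u_n,v_n,x_{n,i})$ on Hilbert spaces $L_n$, and pairs $(\sigma_n,\sigma_n')$ of representations of the indicated form, such that
$$N(\sigma_n,u_n)>\lambda,\qquad N(\sigma_n',v_n)\le\lambda.$$
The index $c$ may depend on $n$.

Fix a free ultrafilter $\omega$ on $\mathbb N$. Let $K$ and $K'$ be the Hilbert space ultraproducts of $H_{\sigma_n}\otimes L_n$ and $H_{\sigma_n'}\otimes L_n$. On these spaces define
$$\pi(g)=(\sigma_n(g)\otimes u_n(g))_\omega,\qquad\pi'(g)=(\sigma_n'(g)\otimes v_n(g))_\omega.$$
Tensoring with a unitary representation does not change the norm of the defect in any equation of $\mathrm{Rep}$. Thus $\pi$ and $\pi'$ are solutions of $\mathrm{Rep}$.

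The norm of an ultraproduct operator is the ultralimit of the norms. So $\|h_\pi\|\ge\lambda>\theta$ and $\|h_{\pi'}\|\le\lambda<1$. By (2), $\pi$ has a fixed vector $\xi\ne0$, while $\pi'$ has no nonzero fixed vector. We reach a contradiction by constructing one.

In (a) and (b), let $J^{(n)}$ be the isometry of Lemma 1 from the smaller of the two representation spaces to the larger. For $a\in T$, tensor the corresponding projection of Lemma 1 with $1_{L_n}$, and let $E_a$ be the ultraproduct. The $E_a$ are mutually orthogonal and sum to $1$. They act on $K'$ in case (a) and on $K$ in case (b).

(a) Put $Z_i=(J^{(n)}\otimes x_{n,i})_\omega$. Then
$$\sum_iZ_i^*Z_i=\pi(e),\qquad Z_i\pi(g)=\pi'(\alpha_j(g))Z_i\quad(g\in G).$$
Hence some $\zeta=Z_i\xi$ is nonzero, and $\zeta$ is fixed by $\pi'(\alpha_j(G))$. The sum over left cosets
$$\eta=\sum_{a\in T}\pi'(a)\zeta$$
is therefore fixed by $\pi'(G)$. The term $\pi'(a)\zeta$ lies in the range of $E_a$, so the terms are mutually orthogonal. One of them is $\zeta$. Thus $\eta\ne0$.

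(b) Put $Z_i=(J^{(n)*}\otimes x_{n,i})_\omega$. Then $Z_i\pi(\alpha_j(g))=\pi'(g)Z_i$, so every $Z_i\xi$ is fixed by $\pi'$. Also $\sum_i\|Z_i\xi\|^2=\|E_0\xi\|^2$. Since $E_a\pi(a)=\pi(a)E_0$,
$$\xi=\sum_aE_a\pi(a)\xi=\sum_a\pi(a)E_0\xi.$$
Thus $E_0\xi\neq0$, and some $Z_i\xi$ is nonzero.

(c) The operators $Z_i=(1\otimes x_{n,i})_\omega$ intertwine $\pi$ with $\pi'$, and $\sum_iZ_i^*Z_i=\pi(e)$. Again some $Z_i\xi$ is a nonzero fixed vector. ∎

## 4. Proofs of Theorem A and Corollary B

### A copy of $\mathcal R$

Let $H_0,H_1,\dots$ be nonzero finite-dimensional Hilbert spaces with $\dim H_{t+1}\le8\dim H_t$. Choose projections $f_t\in\mathcal R$ of trace $9^{-t}$. Splitting $f_t$ into nine projections of equal trace gives partial isometries $V_{t,i}\in\mathcal R$ with
$$\sum_{i=1}^9V_{t,i}^*V_{t,i}=f_t,\qquad V_{t,i}V_{t,i}^*=f_{t+1}.$$
In the II$_\infty$ factor $B(\bigoplus_tH_t)\bar\otimes\mathcal R$, the projection $P=\sum_t1_{H_t}\otimes f_t$ has trace
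$$\sum_t9^{-t}\dim H_t\le9\dim H_0<\infty.$$
Every finite amplification of $\mathcal R$ is isomorphic to $\mathcal R$, by Murray and von Neumann. Therefore
$$\mathcal N=P\Big(B\big(\textstyle\bigoplus_tH_t\big)\bar\otimes\mathcal R\Big)P\cong\mathcal R.\tag{5}$$

### Proof of Theorem A

Take $r=1$ and $H_k=\ell^2(Y_k)$. In $\mathcal N$, define
$$u(g)=\sum_{k\ge0}\rho_k(g)\otimes f_k,\qquad x_i=\sum_{k\ge0}J_k\otimes V_{k,i}.$$
In each sum, the terms are partial isometries with mutually orthogonal initial spaces and mutually orthogonal ranges. The sums therefore converge strongly to contractions. The map $u$ is a unitary representation of $\Gamma$ in $\mathcal N$, and Lemma 1 gives
$$\sum_{i=1}^9x_i^*x_i=1,\qquad x_iu(g)=u(\alpha(g))x_i.$$
Thus $(u,x)$ solves $u\prec u\circ\alpha$. Moreover $N(\rho_0,u)=1$, since $\rho_0\otimes\rho_0$ has a nonzero fixed vector. Let
$$B=C^*(u(S),x_1,\dots,x_9)\subset\mathcal N\cong\mathcal R.$$

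Suppose $B$ embeds in an ultraproduct of exact algebras $A_n$, over any index set, or in $\prod A_n/\bigoplus A_n$. Lift the generators to families of contractions $(u_n,x_{n,i})$. The defects in $u\prec u\circ\alpha$ tend to zero, along the ultrafilter or as $n\to\infty$ respectively. The embedding is isometric on $M_7(B)$, so $N(\rho_0,u_n)$ has ultralimit $1$, respectively limit superior $1$.

Hence, for some single index $n$, we have a $\delta_1$-solution in $A_n$ such that $\rho_0$ occurs in $u_n$. By Lemma 3(a) and induction, every $\rho_k$ occurs in this same $u_n$. The $\rho_k$ are irreducible and have unbounded dimension, which contradicts Lemma 2. ∎

### Proof of Corollary B

A finite type I von Neumann algebra is a product of algebras $M_n(C(X_n))$. It is residually finite-dimensional, hence quasidiagonal. This proves (1)⇒(2), and (2)⇒(3) holds by definition.

A separable MF algebra embeds in an ultraproduct of matrix algebras: group the coordinates into long finite blocks, so that the norms of a countable dense set of elements converge. Each matrix algebra embeds in $\mathcal O_2$. This proves (3)⇒(4).

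If (1) fails, then $\mathcal M$ has a nonzero direct summand that is properly infinite or of type II₁. In the first case it contains $B(\ell^2)$, and hence $\mathcal R$. In the second case, pass to a further summand with a faithful normal tracial state. Repeated halving of projections gives a unital copy of the CAR algebra there, and its weak closure is $\mathcal R$. In both cases $\mathcal M$ contains $B$, so (4) fails by Theorem A. ∎

## 5. Encoding computations

Lemma 3 implements the increment and decrement of a counter. We also need a test for zero. Throughout this section $r=3$.

### The zero test

Let $\gamma_j\in G$ be the translation by $(2,0,0)$ in the $j$-th factor. For a tuple $w$, define the $7\times7$ matrix
$$\Delta_j(w)=1\otimes w(e)-\frac1{|S_0|}\sum_{s\in S_0}\rho_0(s)\otimes w(\iota_j(s)).$$
The system $\mathrm{Test}_j(u,v,w)$ consists of $\mathrm{Rep}(u)$, $\mathrm{Rep}(v)$, $\mathrm{Rep}(w)$ and
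$$\begin{gathered}u(s)=v(s)+w(s)\quad(s\in S),\\ v(\gamma_j)=v(e),\qquad D\,\Delta_j(w)=(1-\theta)(1\otimes w(e)),\end{gathered}\tag{6}$$
where $D$ is a $7\times7$ matrix of further variables.

**Lemma 4.** *There is $\delta_2>0$ with the following property, for all $j$ and $c$. Suppose $\rho_c$ occurs in $u$ in a $\delta_2$-solution of $\mathrm{Test}_j(u,v,w)$. Then $\rho_c$ occurs in $v$ if $c_j=0$, and it occurs in $w$ if $c_j>0$.*

*Proof.* Otherwise, for some fixed $j$, there are $1/n$-solutions on Hilbert spaces $L_n$ and indices $c(n)$ for which the assertion fails. After passing to a subsequence, either $c(n)_j=0$ for all $n$, or $c(n)_j>0$ for all $n$.

As in Lemma 3, tensor with $\rho_{c(n)}$ and take ultraproducts. This gives solutions $\pi_u,\pi_v,\pi_w$ of $\mathrm{Rep}$ on one Hilbert space, and $\pi_u$ has a nonzero fixed vector. The projections $\pi_v(e)$ and $\pi_w(e)$ are orthogonal, because their sum is a projection. Thus $\pi_u=\pi_v\oplus\pi_w$.

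We show that $\pi_w$ has no nonzero fixed vector in the first case, and that $\pi_v$ has none in the second. The other summand must then have one. By (2), the corresponding numbers $N$ have ultralimit $1$, contrary to the assumed failure.

*Case $c(n)_j=0$.* The $j$-th factor of $G$ acts in $\rho_{c(n)}$ as $\rho_0\otimes1$. So the last equation of (6) gives a bounded operator $\widehat D$ with
$$\widehat D\Big(\pi_w(e)-\frac1{|S_0|}\sum_{s\in S_0}\pi_w(\iota_j(s))\Big)=(1-\theta)\pi_w(e).$$
Applied to a vector $\xi$ fixed by $\pi_w$, this gives $0=(1-\theta)\xi$.

*Case $c(n)_j>0$.* Suppose $\pi_v$ fixes a unit vector $\xi$, represented by unit vectors $\xi_n\in\ell^2(Y_{c(n)};L_n)$. Put $F_n(y)=\|\xi_n(y)\|$. Let $\beta_n$ be the permutation representation of $G$ on $\ell^2(Y_{c(n)})$ obtained by dropping the phases from $\rho_{c(n)}$. For $s\in S$,
$$|\langle(\rho_{c(n)}(s)\otimes v_n(s))\xi_n,\xi_n\rangle|\le\langle\beta_n(s)F_n,F_n\rangle\le1.$$
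Hence $\langle h_{\beta_n}F_n,F_n\rangle\to1$ along $\omega$. The action is transitive and $F_n\ge0$. By (1), the $\ell^2$-distance from $F_n$ to the constant function $|Y_{c(n)}|^{-1/2}$ tends to zero. Consequently the $\ell^1$-distance from $F_n^2$ to the uniform probability measure tends to zero.

The operator $\rho_{c(n)}(\gamma_j)$ is diagonal. Using $v(\gamma_j)=v(e)$ and $\pi_v(e)\xi=\xi$, we obtain
$$1=\langle\pi_v(\gamma_j)\xi,\xi\rangle=\lim_\omega\langle(\rho_{c(n)}(\gamma_j)\otimes1)\xi_n,\xi_n\rangle=\lim_\omega\operatorname{tr}\rho_{c(n)}(\gamma_j),$$
where $\operatorname{tr}$ is the normalized trace. But for $k\ge1$,
$$\sum_{y\in Y_k}e^{4\pi iy_1}=\sum_{2^{k+1}y=0}e^{4\pi iy_1}-\sum_{2^ky=0}e^{4\pi iy_1}\in\{-8,0\}.$$
So all these traces are at most $0$, a contradiction. ∎

### The system $\Sigma_M$

A *counter machine* has finitely many states, including a start state $q_0$ and two halting states, $\mathrm{acc}$ and $\mathrm{rej}$. Its counters take values in $\mathbb N_0$ and start at zero. Each nonhalting state carries one instruction, of one of two kinds.

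- $\mathrm{Inc}(j,q')$: increase counter $j$ and go to $q'$.
- $\mathrm{Dec}(j,q',q'')$: if counter $j$ is zero, go to $q'$; otherwise decrease it and go to $q''$.

By Minsky's theorem [Mi, Chapter 14], one can compute from $M$ a two-counter machine that accepts, rejects or runs forever exactly as $M$ does. Add a third counter, increased before every original instruction. Let $(q_t,c(t))$ be the state and the counter values of the resulting machine at time $t$. If the run is infinite, then $c(t)_3\to\infty$.

Write $\mathbf0=(0,0,0)$. The system $\Sigma_M$ consists of the following. Each instance of $\prec$ and $\mathrm{Test}$ has its own auxiliary variables.

1. $\mathrm{Rep}(u_q)$ for every state $q$, and $u_{\mathrm{rej}}(s)=0$ for $s\in S$.
2. For a column of 343 variables $z=(z_y)_{y\in Y_{\mathbf0}}$ and the distinguished variable $p$,
$$p=z^*z,\qquad(\rho_{\mathbf0}(s)\otimes u_{q_0}(s))z=z\quad(s\in S).$$
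3. If $q$ carries $\mathrm{Inc}(j,q')$, the system $u_q\prec u_{q'}\circ\alpha_j$.
4. If $q$ carries $\mathrm{Dec}(j,q',q'')$, the systems
$$\mathrm{Test}_j(u_q,v_q,w_q),\qquad v_q\prec u_{q'},\qquad w_q\circ\alpha_j\prec u_{q''}.$$

All coefficients are rational. The number $\theta$ and the presentation of $G$ are fixed, so $\Sigma_M$ is computable from $M$.

### Proof of Theorem C

**Approximate solutions follow the run.** Choose a positive rational $\delta<\min(\delta_1,\delta_2,\lambda,1/2)$ such that
$$1-\frac{343\,\delta}{\sqrt{1-2\delta}}>\lambda.$$
This choice does not depend on $M$.

In a $\delta$-solution of $\Sigma_M$, we have $\|z\|^2\ge1-2\delta$ and $\|(\rho_{\mathbf0}(s)\otimes u_{q_0}(s))z-z\|\le343\,\delta$. Hence $\rho_{\mathbf0}$ occurs in $u_{q_0}$. Lemmas 3 and 4 now give, by induction on $t$,
$$\rho_{c(t)}\text{ occurs in }u_{q_t}\text{ at every time $t$ of the run.}\tag{7}$$

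If $M$ rejects, (7) is impossible, because $N(\sigma,u_{\mathrm{rej}})\le\delta<\lambda$ for all $\sigma$.

If $M$ never halts, some state $q$ is visited infinitely often. By (7), irreducible representations of unbounded dimension occur in $u_q$. By Lemma 2, the ambient algebra is not exact.

**A run that does not reject gives a solution.** Say that a finite-dimensional unitary representation of $G$ has *level $c$* if its restriction to the translation subgroup $(\mathbb Z^3)^3$ is a sum of characters belonging to $Y_c$. We construct representations $\sigma_t$ of level $c(t)$ on spaces $H_t$, and isometries $W_t:H_t\to H_{t+1}$. Start with $\sigma_0=\rho_{\mathbf0}$.

- If step $t$ increases counter $j$, let $\sigma_{t+1}=\operatorname{Ind}_{\alpha_j(G)}^G(\sigma_t\circ\alpha_j^{-1})$. Let $W_t$ be the inclusion at the identity coset, so that $W_t\sigma_t(g)=\sigma_{t+1}(\alpha_j(g))W_t$.
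- If step $t$ decreases counter $j$, let $\sigma_{t+1}=\sigma_t\circ\alpha_j$ and $W_t=1$.
- If step $t$ finds counter $j$ equal to zero, let $\sigma_{t+1}=\sigma_t$ and $W_t=1$.

Composition with $\alpha_j$ doubles the $j$-th component of each character, so the level is correct after a decrement. In the increment case, the coset representatives commute with all translations. So on translations, $\sigma_{t+1}\circ\alpha_j$ is a sum of eight copies of $\sigma_t$. Since $Y_{k+1}$ is the full preimage of $Y_k$ under doubling, $\sigma_{t+1}$ has level $c(t)+1_j$. In all cases $\dim H_{t+1}\le8\dim H_t$.

If the run is infinite, work in the algebra $\mathcal N\cong\mathcal R$ of (5), with its $f_t$ and $V_{t,i}$. If the run accepts, work in the matrix algebra $B(\bigoplus_tH_t)$, and use the scalars $f_t=V_{t,1}=1$ and $V_{t,i}=0$ for $i>1$. In either case, put
$$u_q(g)=\sum_{t:\,q_t=q}\sigma_t(g)\otimes f_t.$$
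Then $\mathrm{Rep}(u_q)$ holds, and $u_{\mathrm{rej}}=0$. If $q$ tests counter $j$, let $v_q$ and $w_q$ be the parts of this sum with $c(t)_j=0$ and $c(t)_j>0$, respectively.

Each instance of $\prec$ corresponds to one branch of one instruction. Let $I$ be the set of times at which that branch is taken, and put
$$x_i=\sum_{t\in I}W_t\otimes V_{t,i}.$$
These are contractions with $\sum_ix_i^*x_i=\sum_{t\in I}1_{H_t}\otimes f_t$, as required. The intertwining equations hold term by term.

Next we check (6). The first equation holds by construction. We have $v_q(\gamma_j)=v_q(e)$ because the points of $Y_0$ have order two. The representation $\rho_0\otimes(w_q\circ\iota_j)$ has no nonzero $\mathbb Z^3$-fixed vector, since $y+y'\neq0$ whenever $y\in Y_0$ and $y'\in Y_k$ with $k\ge1$. By (1) for $\Gamma$,
$$\Delta_j(w_q)\ge(1-\theta)(1\otimes w_q(e)).$$
Take $D=(1-\theta)\Delta_j(w_q)^{-1}$, with the inverse computed in the corner of $1\otimes w_q(e)$. If that corner is zero, take $D=0$. Then $D$ is a contraction, and so are its entries.

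Finally, let $e_{y,y'}$ be the matrix units of $B(H_0)$, fix $y_0\in Y_{\mathbf0}$, and put
$$z_y=343^{-1/2}e_{y,y_0}\otimes f_0,\qquad p=e_{y_0,y_0}\otimes f_0.$$
Then $p=z^*z$ has norm one. The remaining equations for $z$ hold because $\rho_{\mathbf0}\otimes\rho_{\mathbf0}$ fixes $\sum_y\delta_y\otimes\delta_y$. This gives the required solution. ∎

### Proof of Corollary D

For a C\*-algebra $A$, put
$$d_A(M)=\inf_x\max\Big(1-\|p\|,\ \max_{Q\in\Sigma_M}\|Q(x)\|\Big),$$
where $x$ ranges over tuples of contractions in $A$, one of whose entries is $p$. Then $1-d_A(M)$ is the value in $A$ of a universal sentence computable from $M$. Computability of the universal theory means that such values can be approximated by an algorithm to any given precision.

(1) Suppose $A$ contains every $M_n$. By Theorem C, $d_A(M)=0$ if $M$ accepts, and $d_A(M)\ge\delta$ if $M$ rejects. Approximating $d_A(M)$ within $\delta/3$ would give a computable set containing all accepting machines and no rejecting machine. These two classes are recursively inseparable, so there is no such algorithm.

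(2) A *computable presentation* of $C$ is a generating sequence for which the norms of \*-polynomials in the generators, with coefficients in $\mathbb Q(i)$, are uniformly computable [FGH]. Given one, the set
$$\{M:d_C(M)<\delta\}$$
is recursively enumerable. Indeed, the polynomials of norm less than one are dense in the unit ball, and strict inequalities between computable reals can be verified in finite time.

Suppose $C$ is also locally universal. If $M$ does not reject, the solution from Theorem C embeds in an ultrapower of $C$, so $d_C(M)=0$. If $M$ rejects, then $d_C(M)\ge\delta$. The displayed set is therefore the set of machines that do not reject, which is not recursively enumerable. This is a contradiction. ∎

## References

[BHV] B. Bekka, P. de la Harpe and A. Valette, *Kazhdan's Property (T)*, Cambridge University Press, 2008.

[BK] B. Blackadar and E. Kirchberg, Generalized inductive limits of finite-dimensional C\*-algebras, *Math. Ann.* 307 (1997).

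[BO] N. P. Brown and N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, Amer. Math. Soc., 2008.

[Br] N. P. Brown, Invariant means and finite representation theory of C\*-algebras, *Mem. Amer. Math. Soc.* 184 (2006).

[BT] *Higher Brin–Thompson groups are Kazhdan*, arXiv:2610.09524.

[Ec] C. Eckhardt, *Non-MF groups and non-finite full group C\*-algebras*, preprint, 2026 (cited from memory).

[FGH] A. Fox, I. Goldbring and B. Hart, *Locally universal C\*-algebras with computable presentations*, arXiv:2303.02301.

[Ga] J. Gabe, Quasidiagonal traces on exact C\*-algebras, *J. Funct. Anal.* 272 (2017).

[GH] I. Goldbring and B. Hart, The universal theory of the hyperfinite II₁ factor is not computable, *Bull. Symb. Log.* 30 (2024).

[GS] I. Goldbring and T. Sinclair, *On Kirchberg's embedding problem*, arXiv:1404.1861.

[JNVWY] Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, *MIP\* = RE*, arXiv:2001.04383.

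[Mi] M. Minsky, *Computation: Finite and Infinite Machines*, Prentice-Hall, 1967.

[Mo] M. Moradi, *Quasidiagonal traces need not form a face*, arXiv:2609.18793.

[OA] OpenAI, *An explicit obstruction to nuclear norm-ultrapower embeddings*, manuscript, 2026 (cited from memory).

[Oz] N. Ozawa, *The hyperfinite II₁ factor is not quasidiagonal*, arXiv:2609.08892.

[Pi] G. Pisier, Quantum expanders and geometry of operator spaces, *J. Eur. Math. Soc.* 16 (2014).

[STW] C. Schafhauser, A. Tikuisis and S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902.

[TWW] A. Tikuisis, S. White and W. Winter, Quasidiagonality of nuclear C\*-algebras, *Ann. of Math.* 185 (2017).

[Wa] S. Wassermann, C\*-algebras associated with groups with Kazhdan's property T, *Ann. of Math.* 134 (1991).
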